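\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\coker}{coker}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{Positive Ricci curvature, stable stems and exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that every element of order prime to $6$ in the stable homotopy groups of spheres is represented by a framed manifold of positive Ricci curvature. As an application, every homotopy sphere of dimension $n\ge7$ and order prime to $6$ carries a metric for which the sum of any seven Ricci eigenvalues is positive. The number seven does not depend on $n$.
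\end{abstract}
\maketitle

\section{Introduction}

A Riemannian $n$-manifold has \emph{$k$-positive Ricci curvature} if, at each point, the sum of any $k$ eigenvalues of its Ricci tensor is positive. Thus $k=n$ means positive scalar curvature and $k=1$ means positive Ricci curvature. A \emph{framed} manifold is a closed manifold with a stable trivialization of its tangent bundle. The framed bordism group is the stable stem $\pi_n^s$. Every homotopy $n$-sphere can be framed, and so has a class in $\coker J=\pi_n^s/\operatorname{im}J$ \cite{KM63}.

How much of the geometry of the round sphere survives on an exotic one? Qian and Tang \cite{QT15} showed that a family of parallel hypersurfaces of constant mean curvature with two focal points always does, for $n>4$. The sign of the curvature is more sensitive. For $n\geq5$, a homotopy sphere admits positive scalar curvature exactly when its $\alpha$-invariant vanishes \cite{Hi74,St92}. Whether the same holds for Ricci curvature is a long-standing problem.

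Wraith \cite{Wr97} settled it for the spheres whose class in $\coker J$ is zero. The other examples known to us come from plumbings or from quotients of special bundles. Many of these now have positive sectional curvature, in infinitely many dimensions \cite{GG26,HLY26,LLY26}, but they form special families. For general homotopy spheres one has positive Bakry--\'Emery curvature \cite{Li26}, and one has Wolfson's surgery theorem \cite{Wo12} (see also \cite{CW17}), which yields $k$-positive Ricci curvature only for $k$ growing linearly with $n$. Ricci positive generators of bordism groups have been studied rationally in \cite{HH26}.

Our aim is to treat the whole of $\coker J$ at the primes $p\ge5$. The first result shows that at these primes no framed bordism invariant obstructs positive Ricci curvature.

\begin{thm}\label{A}
For $n\ge2$, every element of $\pi_n^s$ of order prime to $6$ is represented by a connected framed manifold of positive Ricci curvature.
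\end{thm}

\begin{thm}\label{B}
Let $\Sigma$ be a homotopy sphere of dimension $n\ge7$ whose class in $\coker J$ has order prime to $6$. Then $\Sigma$ admits a metric of $7$-positive Ricci curvature.
\end{thm}

\begin{rem}
Theorem \ref{B} covers every homotopy sphere of order prime to $6$. It does not solve the problem above: we do not know how to replace $7$ by $1$, and the primes $2$ and $3$ are out of reach of our construction.
\end{rem}

Both theorems rest on one construction. For a prime $p\geq 5$, let $X\subset PU(p)$ be the Heisenberg group of order $p^3$. It acts by conjugation on $SU(p)$ and on $V=\mathfrak{su}(p)$. Let $N$ be a closed manifold, immersed self-transversally in $S^n$, whose normal bundle is associated by $V$ with a principal $X$-bundle. Different components may belong to different primes. Replace each normal disc by $SU(p)$ minus a disc, taking products where branches cross, and call the result $M(N)$.

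\begin{thm}\label{Main}
After $N$ has been changed by a bordism of such immersions, $M(N)$ admits a metric of positive Ricci curvature.
\end{thm}

No curvature assumption is made on $N$. To insert $SU(p)$ we need very sharp cones normal to $N$. Warping a tiny $2$-sphere produces such cones, as in \cite{HNW25,Zh26}, but only along submanifolds which are unions of these $2$-spheres, and $N$ is not of this kind. The main new point is to make $N$ a ``staircase'' lying in a normal crossing union of such submanifolds.

The second ingredient is a theorem of Kahn--Priddy type: the manifolds $M(N)$ represent all of $\coker J$ away from $6$ (compare \cite{KP78,Pr78}). The third is a surgery theorem in which $k$ does not grow.

\begin{prop}\label{surgery}
Let $n\ge7$. Surgery on a sphere of dimension at most $n/2$ preserves the existence of a metric of $7$-positive Ricci curvature on a closed $n$-manifold.
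\end{prop}

Section 2 contains a curvature formula, and Section 3 constructs the metrics on the fibre. Theorem \ref{Main} is proved in Section 4 and Theorem \ref{A} in Section 5. The last section proves Proposition \ref{surgery} and Theorem \ref{B}.

\section{Metrics along an arrangement}

An \emph{arrangement} in an $m$-manifold is a self-transverse immersion of a closed manifold whose components have codimension at least $3$. Its local branches are called \emph{sheets}.

Fix a Euclidean metric on the normal bundle. Applying the relative tubular neighbourhood theorem to the strata, deepest first, we obtain compatible tubular neighbourhoods. This means that near a point on $k$ sheets there are coordinates $(z,y_1,\dots,y_k)$ in which the $\nu$-th sheet is $\{y_\nu=0\}$, the vector $y_\nu$ is an orthonormal fibre coordinate, and the bundle projection forgets $y_\nu$. (At each stage, the prescribed fibre metric is matched by multiplying $y_\nu$ by a positive matrix depending on the other coordinates.) The same induction gives an \emph{adapted} metric near the arrangement, that is, one of the form
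\[
g=\sum_\nu|Dy_\nu|^2+g',\qquad Dy_\nu=dy_\nu+\omega_\nu(z)y_\nu .
\]
Here $D$ is a metric connection and $g'$ is a form in $dz$, whose coefficients may depend on all coordinates. Put $r_\nu=|y_\nu|$ and
\[
g^\ell=g+\sum_\nu(e^{2\ell_\nu}-1)\bigl(|Dy_\nu|^2-dr_\nu^2\bigr).
\]
Thus the spheres around the $\nu$-th sheet are multiplied by $e^{\ell_\nu}$.

A \emph{profile} is a triple $(\ell,u,f)$ of functions of $s=\log r_\nu$, which may also depend on the point of the sheet. In this section a prime denotes $\partial_s$. For $h>0$ put $\Ric_h=\Ric-2h^{-1}\Hess h$. This is the horizontal Ricci tensor of the warped product with fibre $h^2g_{S^2}$.

\begin{lem}\label{formula}
Let $G=e^{2\varphi+2\sum u_\nu}g^\ell$ and $h=e^{\psi+\sum f_\nu}$, with $\varphi,\psi$ smooth. Suppose that $\ell$, and the first two derivatives of the profiles in $s$ and along the sheets, are bounded by $C_0$. Then, with $r=\min r_\nu$ and norms taken in $g^\ell$,
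\begin{equation}\label{ric}
\Ric_h(G)=\sum_\nu r_\nu^{-2}\bigl(L_\nu+O(\ell_\nu'^2+u_\nu'^2+f_\nu'^2)\bigr)+O(1/r).
\end{equation}
The first error constant depends only on $m$, and the second only on $g,\varphi,\psi,C_0$. For a sheet of codimension $e$, with $j=(m-2)u+2f$, the eigenvalues of $L_\nu$ are
\[
\begin{array}{ll}
T=-u''-(e-2)u' &\text{along the sheet},\\
T-(e-1)(\ell'+\ell'')-j''+j' &\text{radially},\\
T+(e-2)(e^{-2\ell}-1)-(2e-3)\ell'-\ell''-j' &\text{along the normal spheres}.
\end{array}
\]
If, for $r_\nu\le\delta$, the tensor added to $g$ and the functions $u_\nu,f_\nu$ have uniformly bounded derivatives in $y_\nu/\delta$ and along the sheet, then $O(1/r)$ can be replaced by $O(1/\max(r,\delta))$.
\end{lem}

\begin{proof}
At a given point, choose coordinates in which $\omega_\nu=0$ and $g'$ is Euclidean there. Freeze $\varphi$, $\psi$ and the dependence of the profiles on the sheets. On the ball of radius $r/2$ (or $\max(r,\delta)/2$), rescaled to unit size, this changes the metric and $\log h$ by $O(r)$ (or $O(\max(r,\delta))$) in $C^2$. That accounts for the last term.

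The frozen metric is conformal to a product of a flat factor and factors $dr^2+e^{2\ell}r^2g_{S^{e-1}}$. The formulas for warped products and conformal changes give $L_\nu$. The remaining terms are quadratic in first derivatives.
\end{proof}

We use two kinds of profiles. In both, $a\ge0$ is a function with $a'\ge-a/2$, and $\ell\le0$. The constant $\kappa_0=\kappa_0(n)>0$ is small.
\begin{itemize}
\item[(I)] $j=0$, $u'=-a$, $a\le\kappa_0$, and $|\ell'|+|\ell''|\le\kappa_0a$.
\item[(II)] $j=(n-2)u$, $\ell'=-a$, $u'=-\kappa a$, with $0<\kappa\le\kappa_0$ and $a\le\kappa_0\kappa$.
\end{itemize}
In (II), either $m=n$ and $f=0$, or $m=n-2$ and $f=u$. As $e\geq3$, we have $T\ge a/2$ in case (I) and $T\ge\kappa a/2$ in case (II). Hence the term of the sheet in \eqref{ric}, including its quadratic error, is at least
\begin{equation}\label{lower}
\frac{a}{4r^2}\,g^\ell\quad\text{in case (I)},\qquad
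\frac{a}{r^2}\Bigl(\frac\kappa4\,g^\ell+\frac12dr^2\Bigr)\quad\text{in case (II)}.
\end{equation}
For a sum of such profiles these lower bounds add, and in case (I) only the total $\ell$ has to be nonpositive.

\section{Metrics on the fibre}

Let $p\ge5$ and $d=p^2-1$, and let $\xi$ be a primitive $p$-th root of unity. The group $X\subset PU(p)$ is generated by the cyclic shift and $\operatorname{diag}(\xi^{k^2})$. It preserves the decomposition $V=V_1\oplus V_2\oplus V_3$ into the diagonal matrices, the matrices with entries in the positions $(k,k\pm1)$ modulo $p$, and the rest. Each summand has dimension at least $3$.

Put $F=SU(p)\setminus\{1\}$. Fix a smooth equivariant proper map $\Psi:F\to V$ of the form $\Psi(\exp v)=\phi(|v|)v/|v|^2$, where $\phi$ is a cutoff equal to $1$ near $0$ and $\Psi=0$ away from a small ball. We use $\Psi$ to identify the end of $F$ with the end of $V$.

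\subsection{A convex core}
The next statement is an invariant version of a core metric in the sense of \cite{Pe97,Bu19}. The combination of a Cheeger deformation with a conformal change near the singular orbits follows an idea of \cite{SW15}.

\begin{prop}\label{core}
The complement of a ball around $1$ in $SU(p)$ has a conjugation invariant metric with $\Ric>0$ and strictly convex boundary. The boundary metric is joined to the round metric of $S(V)$ through invariant metrics with $\Ric>0$.
\end{prop}

\begin{proof}
The orbit space is the alcove $Q=\{x_1\ge\dots\ge x_p\ge x_1-1,\ \sum x_i=0\}$, on which $\rho=|x|\le\sqrt p/2$. We use metrics $g_Q+\sum_{\alpha>0}a_\alpha^2g_\alpha$, where $g_\alpha$ is the standard form on the root plane of the flag manifold. The bi-invariant metric has $g_Q$ flat and $a_\alpha=2\sin\pi\alpha$. By torus invariance, the horizontal space and the root planes are orthogonal for $\Ric$. The horizontal part is $\Ric(g_Q)-2\sum a_\alpha^{-1}\Hess a_\alpha$.

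\smallskip\noindent\textbf{Step 1: the orbit space.}
Put $t=\frac12-\rho$ and $g_Q=dt^2+w(t)^2g_{S^{p-2}}$, with $w=\rho$ for $t\le0$. Dots denote $t$-derivatives. For $t\le0$ choose a positive function $L$ on $Q$, decreasing and strictly concave in $\rho$, with $\dot L/L=2/\sqrt p$ at $t=0$. For $t\ge0$ put $v=\dot w/w$ and $u=\dot L/L$, and solve
\[
\dot v=2p-3,\qquad \ddot L=-2L .
\]
Then $v$ increases from $-2$ to $0$ in time $t_0=2/(2p-3)$. On this interval
\[
u\ge 2/\sqrt p-t(4/p+2)>0 .
\]
Therefore $H=(p-2)v+p(p-1)u$ is bounded below by an affine function which is positive at both ends.

The form $W=\Ric(g_Q)-p(p-1)L^{-1}\Hess L$ has the eigenvalues
\[
-(p-2)(\dot v+v^2)+2p(p-1)\ge p+2,\qquad -\dot v+\frac{p-3}{w^2}-vH\ge 2p-9 .
\]
So $W>0$, and this persists when we smooth the second derivatives at $t=0$. Just after $t_0$, decrease $\dot v$ and stop at a time $t_1$ where $\ddot w<0$ and $\dot w>0$ is very small.

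On $\{t\le t_1\}$ take a smooth invariant metric $g$ of the above form, with quotient $g_Q$. We require it to be bi-invariant for $t\le0$, and equal to $dt^2+w^2g_{S(V)}$ near $t_1$. For $t\geq-\frac1{20}$, each $a_\alpha$ is a smooth positive multiple of $\hat\alpha=\alpha(x/|x|)$.

\smallskip\noindent\textbf{Step 2: a Cheeger deformation.}
Choose $0<\delta\ll\epsilon\ll b\ll1$. Extend the function $\min\{b(1-x_1+x_p),\epsilon L\}$ from $Q\cap\{\rho\ge\frac12\}$ by the affine Weyl group, mollify it at scale $\delta$, and add $\delta$. Patch the result to $\epsilon L$ in $0.55\le\rho\le0.6$. We obtain a small, smooth, invariant function $l$ with $|dl|\le Cb$.

In the flat part, $l$ is concave except within distance $\delta$ of the wall $x_1-x_p=1$. There $\delta\le l\le 2\delta$ and
\begin{equation}\label{near}
\Hess l\le \frac{Cb}\delta{\sum}'d\alpha^2,\qquad dl^2\le Cb^2{\sum}'d\alpha^2 ,
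\end{equation}
where $\sum'$ runs over the roots with $\alpha$ within $C\delta$ of an integer. Moreover $\Hess_gl\le Cb/l$ in all directions. Indeed, on a root plane the Hessian is $\langle\nabla l,\nabla\log a_\alpha\rangle$. At distance at least $l$ from the walls of $\alpha$ we use $|dl|\le Cb$. At smaller distance we integrate the horizontal bound from the wall, where the normal derivative of $l$ vanishes.

Let $g_l$ be the quotient of the warped product $g+l^2g_{SU(p)}$ by the diagonal action, normalized so that $a_\alpha$ is replaced by $h_\alpha=(a_\alpha^{-2}+l^{-2})^{-1/2}$. Put $\chi_\alpha=l^2/(a_\alpha^2+l^2)$. By O'Neill's formula, all sectional curvatures of $g_l$ are at least $-C-Cb/l^2$.

A root plane has curvature $(k^2-|\nabla h_\alpha|^2)/h_\alpha^2$, where $k=2\sqrt2\,\pi$. The same formula for $g$ gives $|\nabla a_\alpha|\le k+Ca_\alpha^2$. Since
\[
\nabla h_\alpha=\chi_\alpha^{3/2}\nabla a_\alpha+(1-\chi_\alpha)^{3/2}\nabla l,
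\]
this curvature is at least $k^2/(2l^2)$. Hence $\Ric(g_l)\ge l^{-2}$ on the root planes.

The horizontal Ricci tensor of $g_l$ is
\[
\Ric(g_Q)-2\sum_\alpha\Bigl(\chi_\alpha\frac{\Hess a_\alpha}{a_\alpha}+(1-\chi_\alpha)\frac{\Hess l}l\Bigr)
+6\sum_\alpha\frac{l^2(da_\alpha-a_\alpha\,dl/l)^2}{(a_\alpha^2+l^2)^2}.
\]
For $t\le0$ it is uniformly positive. Indeed, the terms $-\Hess a_\alpha/a_\alpha=\pi^2d\alpha^2$ have a positive definite sum, and by \eqref{near} the last sum dominates the convex part of $l$.

Near $t=t_1$, and for $-\frac1{20}\le t\le0$, it has a positive lower bound independent of $\epsilon$. In the first region we use that $g$ has positive curvature and that $\dot w$ is small. In the second we use the strict concavity of $L$ and the fact that some $\chi_\alpha$ is at most $\frac12$. In between, it is at least $W-C\sum\chi_\alpha$.

\smallskip\noindent\textbf{Step 3: a conformal correction.}
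Let $\Phi$ be even, with $\Phi(0)=0$ and $\Phi''(s)=(1+s^2)^{-1}$. Put $\varphi=\epsilon^2\zeta(t)\sum_\alpha\Phi(\hat\alpha/\epsilon)$. Here the cutoff $\zeta$ equals $1$ on the remaining region and falls to $0$ inside the two regions just mentioned.

Then $\varphi$ and $d\varphi$ are $O(\epsilon)$. Horizontally,
\[
\Hess\varphi=\zeta\sum\Phi''(\hat\alpha/\epsilon)\,d\hat\alpha^2+O(\epsilon).
\]
On the root plane of $\beta$, the Hessian is at least $-C\epsilon$. This is because $\sum\Phi(\alpha(x)/\epsilon)$ is convex and invariant under the reflection in $\beta$, so that its derivative in the direction $\beta$ has the sign of $\beta(x)$.

It follows that $\Hess\varphi\ge-C\epsilon$ and $\Delta\varphi\ge C^{-1}\zeta\sum\chi_\alpha-C\epsilon$. For a large constant $\Lambda$ and small $\epsilon$, the metric $e^{-2\Lambda\varphi}g_l$ therefore has $\Ric>0$. The lower bounds are uniform, so they extend to the singular orbits.

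The boundary is strictly convex because $w$ and all $h_\alpha$ increase there. Its metric is a Cheeger deformation of a round metric, and undoing the deformation gives the required path.
\end{proof}

\subsection{Docking the core}
For a metric $\gamma$ and a function $v$, put
\[
E=-\Delta v-(n-2)|dv|^2,\qquad \mathcal P=\Ric_\gamma-(n-2)\Hess v+E\gamma .
\]
Call $(\gamma,v)$ \emph{positive} if $E>0$ and $\mathcal P>0$, and define \emph{nonnegative} likewise. The conformal change formula gives the following rule.

\smallskip
$(*)$ \emph{If the pairs $(\gamma_i,v_i)$ are nonnegative and one of them is positive, then the $n$-dimensional metric $e^{2\sum v_i}(\bigoplus\gamma_i\oplus\text{flat})$ has $\Ric>0$.}
\smallskip

Let $\Theta$ be large and $c$ small. Choose a smooth even function $\beta(r)$ which decreases from $\beta(0)=0$ to $\beta(\infty)=-1$. We require that $A=-\Theta\,d\beta/ds$, where $s=\log r$, satisfies
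\[
0<A\le c,\qquad A'\ge-A/2,\qquad A\ge cr^2\ \ (r\le1),\qquad A=c\ \ (0\le s\le S),
\]
where $S\ge\Theta/c-4$, and that $A'=-A/2$ for large $s$. For $0\le\theta\le\Theta$, the profile $\ell=\theta\beta$, $u=\kappa\theta\beta$ is of type (II), provided $c\le\kappa_0\kappa$. It defines a nonnegative pair.

Let $(P_\theta,u_\theta)$ be the product of three such pairs on $V_1\oplus V_2\oplus V_3$, where
\[
\theta\in\mathcal T=\{\theta\in[0,\Theta]^3:\max\theta_i\ge\Theta-1\}.
\]

\begin{prop}\label{dock}
One can choose $\Theta$, then $\kappa$, then $c$, with the following property. There is a smooth family of $X$-invariant positive pairs $(\gamma_\theta,v_\theta)$ on $F$, $\theta\in\mathcal T$, which agree with $\Psi^*(P_\theta,u_\theta)$ outside a compact set.
\end{prop}

\begin{proof}
Let $C$ denote constants depending only on $n$. Choose $C_1\gg C$, and put $b_0=C_1^{-2}$ and $\zeta=b_0/C_1$. We will take $\Theta$ large, $\kappa\Theta\ll\zeta$ and $c\ll\kappa^2$. The construction is symmetric in the three indices, and in the estimates we assume $\theta_1\ge\Theta-1$.

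Write $P=d\rho^2+\rho^2L_\rho$ in polar coordinates, and now let $s=\log\rho$. The metric $P$ has nonnegative sectional curvature. Its distance spheres have principal curvatures in $[(1-c)/\rho,1/\rho]$. By the Gauss equation,
\[
\Ric(L_\rho)\ge(d-2)(1-c)^2 .
\]
As $\rho\to0$, the volume of $L_\rho$ increases and $L_\rho$ tends to the round metric. Put $s_1=S-1/c$ and $\rho_1=e^{s_1}$. On the sphere $\rho=\rho_1$ we have $e^{\theta_1\beta(r_1)}\le e^{3-\Theta}(\rho_1/r_1)^c$, so that
\begin{equation}\label{vol}
\operatorname{vol}(L_{\rho_1})\le Ce^{-\Theta}.
\end{equation}

\smallskip\noindent\textbf{Step 1: creating an angle deficit.}
For $s\ge s_1$ put $\gamma=e^{2y(s)}P$ and $v=u_\theta+z(s)$, where $y'=-b$ and where $y=z=0$ for $s\ge S$.

Going inwards from $S$, keep $z=0$. Increase $b$ from $0$ to $c/\kappa$ with $|b'|\le\kappa c/C_1$, and then to $b_0$ with $|b'|\le c/C_1$. This takes length less than $1/(2c)$. On the remaining interval put
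\[
b=b_0(1-\omega/2),\qquad z'=-\zeta\omega,\qquad \omega=e^{-(s-s_1)/2}.
\]
The function $\omega$ is cut off at the outer end of this interval. The resulting error is $O(e^{-1/(5c)})\rho^{-2}$, which is negligible below.

Let $a_i$ be the slope of the $i$-th profile and $\mu=\sum a_i/r_i^2$. By \eqref{lower} and the conformal change formula, $e^{2y}E\ge\kappa\mu/8$ and
\begin{align*}
\mathcal P\ge{}&\frac{\kappa\mu}8P+\frac{a_1}{2r_1^2}dr_1^2
+\bigl((d-1)b'-Ccb-C|z'|\bigr)\frac{d\rho^2}{\rho^2}\\
&+\bigl(b+b'-C|z'|\bigr)\frac{P-d\rho^2}{\rho^2}.
\end{align*}
Here the cross terms of $u_\theta$ with $y$ and $z$ are at most $Cb_0\kappa\sum a_i/(r_i\rho)$, and they have been absorbed in the first term.

We have $\mu\ge c/(2\rho^2)$. So the first term dominates all negative terms where $b\le c/\kappa$. Where $b\ge c/\kappa$, we claim that
\begin{equation}\label{radial}
\frac{\kappa\mu}{16}P+\frac{a_1}{2r_1^2}dr_1^2+\frac b2\,\frac{P-d\rho^2}{\rho^2}\ge\frac c{16}\frac{d\rho^2}{\rho^2}.
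\end{equation}
If $r_1\le1$, the first term suffices, since $\rho$ is huge. Otherwise $a_1\ge c/2$. Evaluate on $\rho\partial_\rho+Y$, with $Y\perp\partial_\rho$, and put $q=r_1/\rho$. If $|Y|\le q\rho/2$, the second term is at least $c/16$. If not, the other two terms add up to at least
\[
\frac{\kappa c}{32q^2}+\frac{bq^2}8\ge\frac{\sqrt{b\kappa c}}8\ge \frac c8 .
\]
This proves \eqref{radial}.

In this region the radial coefficient in the bound for $\mathcal P$ is at least $-Cc/C_1$, because $b'=b_0\omega/4$ dominates $C|z'|$ on the last interval. Hence $(\gamma,v)$ is positive. The same computation without $v$ shows that $\Ric_\gamma>0$ for $s_1\le s\le s_1+1$, where $b'\ge b_0/8$.

\smallskip\noindent\textbf{Step 2: the neck.}
Rescale so that the hypersurface $\rho=\rho_1$ has metric $L_{\rho_1}$. Its principal curvatures are then less than $\lambda=1-b_0/4$, whereas $\Ric(\lambda^2L_{\rho_1})>d-2$.

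Join $L_{\rho_1}$ to the round metric through the $L_\rho$, and continue to the boundary metric of Proposition \ref{core}. Rescale every metric of this path to the volume of $\lambda^2L_{\rho_1}$. For large $\Theta$, \eqref{vol} shows that we obtain a path $k_\tau$ with $\Ric>d-2$. It runs from a very small multiple $k_0$ of the boundary metric of the core to $k_1=\lambda^2L_{\rho_1}$. By Moser's method \cite{Mo65}, applied with gradient vector fields, we may assume that the volume form is independent of $\tau$.

As in \cite{CN13}, consider
\[
dt^2+w(t)^2k_{\tau(\eta\log t)},\qquad 1\le t\le e^{1/\eta}.
\]
Here $\tau$ goes from $0$ to $1$ and is constant near the ends, and $w$ is the multiple of $t^{1-\Lambda\eta^2}$ with $dw/dt=1$ at the outer end. Then $dw/dt=1+O(\Lambda\eta)$. After multiplication by $t^2$, the Ricci tensor has a fixed positive lower bound along the link, mixed terms $O(\eta)$, and radial entry $(d-1)\Lambda\eta^2(1-\Lambda\eta^2)-O(\eta^2)$. So it is positive if $\Lambda$ is large and then $\eta$ is small.

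After scaling, the core is more convex than the inner end of the neck, and the outer end of the neck is more convex than $\{\rho=\rho_1\}$. Perelman's gluing theorem \cite{Pe97} says that Ricci positive manifolds glued along isometric boundaries can be smoothed near the seam, keeping $\Ric>0$, if the sum of the outward second fundamental forms is positive. It holds in compact families \cite{BWW19}, and the smoothing commutes with isometries. So $\gamma$ extends over $F$ with $\Ric_\gamma>0$ on the compact part $F'$ bounded by $s=s_1+1$.

\smallskip\noindent\textbf{Step 3: the function.}
Solve $\Delta\varphi=-1$ on $F'$ with zero boundary values. For small $\epsilon$, the function $v_0=z(s_1+\frac12)+\epsilon\varphi$ forms a positive pair with $\gamma$. Since $|u_\theta|\le3\kappa\Theta\ll\zeta$, we have $v_0<v$ near $s=s_1$ and $v_0>v$ near $s=s_1+1$.

Take a regularized minimum of $v$ and $v_0$. Its Hessian and its squared gradient are bounded above by the same convex combination of those of $v$ and $v_0$. Hence it forms a positive pair with $\gamma$. All choices can be made uniformly on $\mathcal T$.
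\end{proof}

\section{The main construction}

Let $\Omega\to S^n$ be an immersed tubular neighbourhood of $N$. Since $X$ is finite, the normal coordinate $y$ is locally a $V$-valued function on $\Omega$. For small $\delta>0$, the manifold $M(N)$ consists of the points $x\in S^n$ together with a choice, for every $\omega\in\Omega$ over $x$, of a point $w_\omega$ in the associated copy of $F$ such that
\begin{equation}\label{defM}
\delta\,\Psi(w_\omega)=y(\omega).
\end{equation}
The point $w_\omega$ is uniquely determined when $|y(\omega)|/\delta$ is large. Self-transversality makes $M(N)$ a smooth closed connected manifold, independent of $\delta$.

\medskip\noindent\textbf{Proof of Theorem \ref{Main}.}
Fix the data of Proposition \ref{dock}, for all primes involved at once, with $c\le\kappa_0\kappa/2$.

Let $B$ be the ball of radius $\pi/4$ in the unit sphere of dimension $m=n-2$, with metric $g_1$. Let $h_0$ be the cosine of the distance to its centre, so that $\Ric_{h_0}(g_1)>0$. For every small $\epsilon$, the sphere $S^n$ has a Ricci positive metric which contains $(B\times S^2,\ g_1+\epsilon^2h_0^2g_{S^2})$. Indeed, take $dr^2+\sin^2r\,g_{S^{n-3}}+h(r)^2g_{S^2}$, where $h$ is concave, equals $\epsilon\cos r$ for $r\le\pi/4$, and closes up smoothly at $\pi/2$. We may assume that $N$ lies in a ball in $B\times S^2$.

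\smallskip\noindent\textbf{Step 1: the staircase.}
For $\{i,j,k\}=\{1,2,3\}$, let $Z_i$ be the double of the disc bundle of $V_j\oplus V_k$ over $N$. One half of $Z_i$ is immersed as $\{y_i=0\}\subset\Omega$. The trivialization of $TZ_i\oplus V_i$ over this half extends stably over $Z_i$. It therefore extends unstably, as $\dim Z_i\le n-3$. By Hirsch's theorem, the immersion extends to all of $Z_i$, inside the same ball.

Cover $S^2$ by the interiors of small closed discs $T$, called tiles, in three colours, so that tiles of one colour are disjoint. Choose maps $q_i:S^2\to S^2$, uniformly close to the identity, such that $q_i$ is a constant $t_T$ on each tile $T$ of colour $i$. Perturb the $Z_i$ generically, and replace $Z_i$ by its pullback under $\mathrm{id}\times q_i$. Then over a tile $T$ of colour $i$ we have
\[
Z_i=H_T\times T,
\]
where $H_T$ is the slice of the old $Z_i$ at $t_T$. By genericity, the $H_T$ together form an arrangement $\mathcal H$ in the interior of $B$. After a perturbation away from these product pieces, the new $Z_i$ form an arrangement $\mathcal Z$ in $B\times S^2$.

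Inside $\Omega$ we have only replaced each $y_i$ by a uniformly close section. Hence the common zero set of the three new sections is compact, and it is bordant to $N$ with its normal structure. We call it $N$ from now on.

Choose functions $\chi_T:S^2\to[0,1]$, supported in the interiors of the tiles, such that at each point some $\chi_T$ equals $1$.

\smallskip\noindent\textbf{Step 2: sharp cones along $\mathcal H$.}
Give the normal bundle of $\mathcal H$ the metric induced by $g_1$, and choose an adapted metric $g$. Let $u=\sum u_\nu$, where $u_\nu=-a\log r_\nu$ near the sheet, cut off at a fixed radius. Put $2f=-(m-2)u$ and $h=h_0e^f$. For any metric $g'$ the Hessians of $u$ cancel, and
\begin{equation}\label{iso}
\Ric_h(e^{2u}g')=\Ric_{h_0}(g')-(\Delta u)g'+O(|du|^2+|du|).
\end{equation}
For $g'=g_1$ and small $a>0$ this is positive, and it is at least $a/(2r^2)$ for small $r=\min r_\nu$.

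Now let $g'$ have the cometric $(1-\lambda)g_1^{-1}+\lambda g^{-1}$, where
\[
\lambda=1-\prod_\nu\bigl(1-\Lambda(\log r_\nu)\bigr).
\]
The function $\Lambda$ vanishes unless $r_\nu$ is very small, equals $1$ near the sheet, and has first two derivatives at most $\eta\ll a$. Both cometrics make $dy_\nu$ orthonormal along the $\nu$-th sheet. So the right side of \eqref{iso} changes by $O(\eta/r^2+1/r)$ and stays positive. We now have $g'=g$ near $\mathcal H$, with profiles of type (I).

Going further inwards, change each profile in three stages.
\begin{enumerate}
\item Decrease $\ell$ slowly from $0$ to $-\Theta$, keeping type (I).
\item Add, by a cutoff, the profile $\ell=-\sqrt r$, $u=f=-\kappa\sqrt r$ of type (II).
\item Let the slope $a$ of the first profile fall to $0$.
\end{enumerate}
By \eqref{lower}, the main term in \eqref{ric} is always at least a fixed multiple of $r^{-3/2}$. The cutoff in (2) costs $O(r^{-3/2})$ where $a/(4r^2)$ is available. The constant in $O(1/r)$ does not depend on where the three stages take place. If they take place at small enough radii, then $\Ric_h>0$ on $B\setminus\mathcal H$.

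The function $\Delta h/h+|\nabla h|^2/h^2$ is bounded above. Indeed, near $\mathcal H$ the function $\log h$ is a smooth function minus $\kappa\sum\sqrt{r_\nu}$, and the Laplacian of the latter term dominates. So for small $\epsilon$ the warped product with fibre $\epsilon^2h^2g_{S^2}$ has $\Ric>0$ in the vertical directions too. Fix such an $\epsilon$.

We have obtained a Ricci positive metric on $S^n\setminus(\mathcal H\times S^2)$. Near $\mathcal H\times S^2$ it has the form of Lemma \ref{formula}, with $m=n$, $h=1$ and an adapted metric $\tilde g=g+e^{2\tilde\psi}g_{S^2}$. The profiles near the sheets are $\ell=-\Theta-\sqrt r$ and $u=-\kappa\sqrt r$.

\smallskip\noindent\textbf{Step 3: confining the cones to their tiles.}
Let $0<\delta\le\delta_1\ll r_0$. Along $H_T\times S^2$, for $r\le r_0$, replace the profile by
\[
\ell=\Theta(1-\chi_T)\beta(r/\delta_1)+\Theta\chi_T\beta(r/\delta)-\bigl((r^2+\delta^2)^{1/4}-\delta^{1/2}\bigr),
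\qquad u=\kappa(\ell+\Theta).
\]
Interpolate to the old profile on $[r_0,2r_0]$. There the change tends to $0$ in $C^2$ as $\delta_1\to0$.

The new profile is of type (II), and by \eqref{lower} it contributes at least $\frac\kappa8(r^2+\delta^2)^{-3/4}$. The error in \eqref{ric} is $O(1/\max(r,\delta))$, uniformly in $\delta$ and $\delta_1$. Fix $r_0$ small, and then $\delta_1$ small. We obtain smooth Ricci positive metrics
\[
G_\delta=e^{2U_\delta}\bar G_\delta\qquad(0<\delta\le\delta_1)
\]
on $S^n$, where $\bar G_\delta=\tilde g^{\,\ell}$ near $\mathcal H\times S^2$.

As $\delta\to0$, the cone along $H_T\times S^2$ stays sharp only where $\chi_T>0$, and these parts belong to $\mathcal Z$. Call a sheet of $\mathcal Z$ \emph{sharp} over a fixed small neighbourhood in $T$ of the support of $\chi_T$. For $x\in S^n$, let $\hat g_x$ be the limit of $\bar G_\delta$ at $x$ as $\delta\to0$, with the terms of the sheets through $x$ omitted. It is continuous along each stratum of $\mathcal Z$. The differentials $dy_\nu$ of the sharp sheets through $x$ are orthonormal for $\hat g_x$.

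\smallskip\noindent\textbf{Step 4: making $\mathcal Z$ orthogonal.}
Extend the normal coordinates $y_\nu$ from the sharp parts to all sheets of $\mathcal Z$. Let $\eta>0$. We claim that we can pull them back by a diffeomorphism isotopic to the identity, without changing them on the sharp parts, so that at every point $x$ the $dy_\nu$ of all sheets through $x$ are orthonormal for $\hat g_x$ up to $\eta$.

We treat the strata in order of decreasing depth. Suppose the claim holds with error $\eta'$ on the deeper strata. Then it holds with error $C\eta'$ at nearby points of the next stratum, where $C=C(n,\Theta)$. The reason is that $\hat g$ changes, up to $o(1)$, only by a bounded rescaling of directions normal to the sheets left behind.

Over the remaining compact part of the stratum, consider on the conormal bundle the straight path $g_\lambda$ from the inner product making the $dy_\nu$ orthonormal to a smooth approximation of $\hat g_x$. The sharp covectors can be kept orthonormal for all $\lambda$. So there are endomorphisms $A_\lambda$ which vanish on the sharp covectors and satisfy
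\[
g_\lambda(A_\lambda\cdot,\cdot)+g_\lambda(\cdot,A_\lambda\cdot)=-\dot g_\lambda .
\]
They exist locally, with size $O(|\dot g_\lambda|)$ where $g_\lambda$ is nearly constant. The conditions are affine, so the local solutions can be patched.

The flow of $A_\lambda$ makes the covectors orthonormal. Realize it by the flow of a fibrewise linear vector field, cut off in a thin tube around the stratum and near the deeper strata. This field has no $y_\nu$-component for sharp $\nu$. The claim follows, starting the induction with a sufficiently small error.

Near $N$, identify the normal bundles of the $Z_i$ isometrically with the flat bundles $V_i$. We use $y=(y_1,y_2,y_3)$ in \eqref{defM}.

\smallskip\noindent\textbf{Step 5: inserting the fibre.}
For $\omega\in\Omega$, let $\theta_i(\omega)$ be $\Theta$ times the sum of the $\chi_T$ of colour $i$. By Step 1, $\theta(\omega)\in\mathcal T$. Let $\varpi:M(N)\to S^n$ be the projection, and define
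\[
\exp\Bigl(2\varpi^*U_\delta+2\sum_\omega(v_\theta-\Psi^*u_\theta)(w_\omega)\Bigr)
\Bigl(\varpi^*\bar G_\delta+\delta^2\sum_\omega w_\omega^*(\gamma_\theta-\Psi^*P_\theta)\Bigr),
\]
with $\theta=\theta(\omega)$ in each summand. This is a well defined smooth tensor, by $X$-invariance. It equals $G_\delta$ unless $|y(\omega)|\le R\delta$ for some $\omega$, where $R$ is fixed.

Take a sequence of such points with $\delta\to0$, and rescale by $1/\delta$. The dependence on $\theta$ and on the background disappears in the limit, and so do the terms of the profiles not involving $\beta(r/\delta)$. A sheet at unbounded rescaled distance contributes only a constant bounded rescaling of some directions normal to it.

Thus, up to a constant factor, a subsequence converges in $C^2$ to a perturbation of a metric as in $(*)$. That metric has one factor $(F,\gamma_\theta,v_\theta)$ for each branch of $N$ at bounded distance, and one nonnegative factor for each further sharp sheet at bounded distance. By Step 4 the perturbation is at most $C\eta$ in $C^2$.

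At least one $F$-coordinate lies in a fixed compact set, and all factors have uniformly bounded geometry. So the unperturbed metrics have a uniform positive lower Ricci bound at these points. This bound and $C$ depend only on the data of Proposition \ref{dock}. Choose $\eta$ accordingly. Then for small $\delta$ our tensor is a metric with $\Ric>0$. \qed

\section{Application to the stable stems}

Fix $p\ge5$. For a finite $p$-group $\Gamma$, an element $u$ of the Burnside ring $A(\Gamma)\otimes\Z_p$ is determined by its marks $u(L)$, which count the fixed points of the subgroups $L$. Let $\mathcal K(\Gamma)$ be the kernel of the map to the representation ring. It consists of the elements whose marks vanish on all cyclic subgroups. It is a lattice of full rank in the space of functions on conjugacy classes of noncyclic subgroups, and all its marks are divisible by $p$.

We use the theorem of Tornehave and Bouc \cite{Bo06,BD15}. It says that $\mathcal K(\Gamma)$ is spanned by elements inflated and then induced from subquotients of two kinds:
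\begin{enumerate}
\item $C_p\times C_p$, with the element having mark $p$ on the whole group and $0$ elsewhere;
\item $X$, with the elements having marks $p$ and $-p$ on two maximal subgroups and $0$ elsewhere.
\end{enumerate}

The map $\Psi:F\to V$ has an equivariant stable framing which is standard near infinity. Indeed, take the left trivialization of $TF$ together with $-1$ on a trivial line. Near infinity, the left trivialization differs from $d\Psi$ by a positive factor and a reflection in $v$, up to a small error. A rotation in the plane spanned by $v$ and the trivial line removes both this reflection and the sign.

Let $SG$ be the space of stable self-maps of spheres of degree one, and let $T_p$ be the Thom space of $V$ over $BX$. The Pontryagin--Thom construction for $\Psi$ gives a based map $\mu:T_p\to SG$. Its restriction to $BX$ comes from an element $u_0\in A(X)$, whose mark at $L$ is the degree of $F^L\to V^L$.

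This degree is $1$ if $V^L\ne0$. If $V^L=0$, then $F^L$ consists of the $p-1$ nontrivial scalars, each counted with sign $-1$. Now $V^L=0$ exactly when $L$ acts irreducibly. Hence $u_0(L)=1-p$ on $X$ and on its $p$ non-diagonal maximal subgroups, and $u_0(L)=1$ otherwise.

\begin{lem}\label{norms}
The group $1+\mathcal K(\Gamma)$ is topologically generated by the multiplicative inductions $N_H^\Gamma(\phi^*u_0)$, for subgroups $H\le\Gamma$ and homomorphisms $\phi:H\to X$.
\end{lem}

\begin{proof}
We use a logarithm modelled on Rezk's \cite{Re06}. Let $\Pi$ be a free group of large rank $m$, and let $E=\Pi/\Pi^p[\Pi,\Pi]$. For a subspace $E'$ of codimension $j$, let $\Pi'$ be its preimage and put $\mu(E')=(-1)^jp^{j(j-1)/2}$. For a surjection $\rho:\Pi\to L$ put
\[
\mathcal L(u)(L)=\sum_{E'\subset E}\frac{\mu(E')}{|E:E'|}\log u(\rho(\Pi')).
\]
This is a linear combination of the $\log u(M)$, for $M$ between $L$ and its Frattini subgroup. The coefficients do not depend on $\rho$, so $\mathcal L$ commutes with pullback along homomorphisms. If $L$ has rank $r\ge2$, the coefficient of $\log u(L)$ is
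\[
\sum_j(-1)^jp^{j(j-1)/2+j(r-1)}\binom{m-r}{j}_{\!p}\equiv1\pmod p .
\]
Thus $\mathcal L$ is the coordinatewise logarithm followed by a triangular matrix with unit diagonal. It preserves the Haar measure on the space of marks.

Next, $\mathcal L$ takes multiplicative induction to additive induction. To see this, recall that $\log(N_H^\Gamma u)(\rho(\Pi'))$ is the sum, over the $\Pi'$-orbits in $\Gamma/H$, of $\log u$ at the stabilizers. Consider one $\Pi$-orbit $\Pi/\Pi_0$, and let $E_0$ be the image of $\Pi_0$ in $E$. Since $\Pi'$ is normal, this orbit contributes
\[
\sum_{E'}\mu(E')\,\frac{\log u(\rho(\Pi'\cap\Pi_0))}{|\Pi_0:\Pi'\cap\Pi_0|},
\]
where the stabilizer is conjugated into $H$. The fraction depends only on $E'\cap E_0$. If $\Pi_0\ne\Pi$, then $E_0\ne E$, and the sum vanishes by Weisner's identity for the M\"obius function $\mu$. So only the fixed points contribute, as in additive induction.

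The restriction of $\mathcal L(u_0)$ to an irreducible $C_p\times C_p$ is a unit times the element (1). The automorphisms of $X$ permute its maximal subgroups transitively. So differences of translates of $\mathcal L(u_0)$ give unit multiples of the elements (2).

Let $U\subset1+\mathcal K(\Gamma)$ be the closed subgroup generated by the elements in the statement. We have shown that $\mathcal L(U)\supset\mathcal K(\Gamma)$. Hence $U$ has at least the measure of $1+\mathcal K(\Gamma)$, and the two groups coincide.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{A}.}
Give $SG$ its multiplicative infinite loop structure, with spectrum $sg$. Then $\mu$ extends to $QT_p\to SG$.

Elements of $\pi_n(QT_p)=\pi_n^s(T_p)$ are bordism classes of immersions $N$ as in Theorem \ref{Main}. The corresponding map sends $x$ to the configuration of the points $\omega$ over $x$, labelled by $y(\omega)$ \cite{KS78}. Its composite to $SG$ is the smash product of the maps $\mu(y(\omega))$, whose transverse preimage is the fibre product \eqref{defM}. So the image of $[N]$ in $\pi_n(SG)=\pi_n^s$ is the class of $M(N)$, suitably framed. The same holds for a wedge of spaces $T_p$.

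At $p$ there is Sullivan's splitting $SG\simeq J\times\operatorname{Cok}J$. The homotopy of the first factor is $\operatorname{im}J$, and the unit map $SG\to BU_\otimes$ is null on the second \cite{MM79,Ma77}. Let $\varepsilon:SG\to SG$ be the projection to the second factor, and let $x\in\pi_n^s$ be $p$-primary. We show that $\varepsilon_*x$ comes from $\pi_n^s(T_p)$.

By the Barratt--Priddy--Quillen theorem and the transfer, there is a map $\iota:B\Gamma\to SG$ which is onto on $p$-local $\pi_n^s$. Here $\Gamma$ is a Sylow subgroup of a large symmetric group. Consequently $\varepsilon_*x$ lies in the image of $\pi_n^s(B\Gamma)$ under the stable map $\Sigma^\infty B\Gamma\to sg$ adjoint to $\varepsilon\iota$.

By the Segal conjecture \cite{Ca84}, $[B\Gamma,SG]$ is the group of elements of augmentation $1$ in $A(\Gamma)\otimes\Z_p$. Its transfers are the multiplicative inductions \cite{Ma77,tD79}. The class $\varepsilon\iota$ is trivial in $K$-theory, so by Atiyah's completion theorem it lies in $1+\mathcal K(\Gamma)$.

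By Lemma \ref{norms}, on any finite skeleton this stable map is a sum of composites
\[
\Sigma^\infty_+B\Gamma\longrightarrow\Sigma^\infty_+BH\longrightarrow\Sigma^\infty_+BX\longrightarrow\Sigma^\infty T_p\longrightarrow sg ,
\]
the first arrow being the transfer. This proves our assertion.

Summing over the primes, every element of order prime to $6$ agrees modulo $\operatorname{im}J$ with the class of some $M(N)$. Changing the framing on a disc removes the difference. Theorem \ref{Main} completes the proof. \qed

\section{Surgery and exotic spheres}

\noindent\textbf{Proof of Proposition \ref{surgery}.}
Wolfson \cite{Wo12} proved that $k$-positive Ricci curvature, $2\le k\le n$, is preserved by surgeries of codimension at least $\max(n+2-k,3)$. This covers spheres of dimension at most $5$. So consider $S^j\times D^{q+1}$ with $6\le j\le q+1$. We may assume that the normal framing is orthonormal.

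\smallskip\noindent\textbf{Step 1: a standard cone.}
Multiply the metric by $e^{2u}$, where $u=-a\log r$ is cut off at a fixed radius. Near $S^j$ this adds to the Ricci tensor a form with eigenvalues $ar^{-2}$ times
\[
-j\ \ (\text{radially}),\qquad q-1\ \ (\text{along }S^j),\qquad n+q-3\ \ (\text{along }S^q),
\]
up to $O(a^2/r^2+a/r)$. Since $6(q-1)>j$, this form is $7$-positive. Elsewhere the change is $O(a)$. The $7$-positive forms are an open convex cone, so for small $a$ the new metric is $7$-positive.

Near $S^j$ we have a margin of order $a/r^2$. As in Step 2 of Section 4, we use it to change the underlying metric slowly in $\log r$, first to a product, and then so as to decrease the normal angle. We arrive at
\[
r^{-2a}\bigl(dr^2+\sigma^2r^2g_{S^q}+g_{S^j}\bigr),
\]
with $\sigma>0$ as small as we like.

\smallskip\noindent\textbf{Step 2: opening the cone into a cusp.}
Write the metric as $ds^2+w^2g_{S^q}+\phi^2g_{S^j}$, with $s$ increasing inwards. Let $U=-w_s/w>0$, and let a dot denote the derivative with respect to $\tau=-\log w$. Define $z$ and $\mu$ by
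\[
\dot\phi=z\phi,\qquad \dot U=-\mu U .
\]
The cone has $z=a/(1-a)$, $\mu=-1$ and $wU\le\sigma$. The Ricci eigenvalues are
\begin{align*}
R_s&=\bigl(jz(\mu-z)-q(1+\mu)-j\dot z\bigr)U^2,\\
R_\phi&=(j-1)\phi^{-2}+\bigl(z(\mu+q-jz)-\dot z\bigr)U^2,\\
R_w&=(q-1)w^{-2}-(q+\mu-jz)U^2 .
\end{align*}
Increase $z$ slowly to $0.4$. Then increase $\mu$ to $0.41$, and keep both constant.

Throughout, $wU$ does not increase. So for small $\sigma$ the eigenvalue $R_w$ exceeds the absolute values of all the terms in $U^2$. Also $R_\phi>0$, as $q\ge5$. It therefore suffices to check that $R_s+6R_\phi>0$. Dropping the term $\phi^{-2}$ and the small terms in $\dot z$, we need
\[
jz(\mu-z)-q(1+\mu)+6z(\mu+q-jz)>0 .
\]
For $\mu=-1$ and $z\le0.4$, the left side is
\[
z(6q-6-j-7jz)\ge z(2.2q-9.8)>0 .
\]
For $z=0.4$ and $\mu=0.41$, it is $0.99q-0.956j+0.984>0$. It is affine in $\mu$, so it is positive throughout.

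\smallskip\noindent\textbf{Step 3: closing up.}
In the last regime $z<\mu$, so $\phi U\to0$ and $w/\phi\to0$. Go far enough and rescale so that $\phi=1$. On an interval of length one, $\log\phi$ and $\log w$ are then as close to constants in $C^2$ as we wish.

We can make them constant, since $R_s$ stays near $0$, $R_\phi$ stays near $j-1$, and $R_w$ is large. Finally attach $D^{j+1}\times S^q$, with a torpedo metric on the disc. Its Ricci tensor is nonnegative with at most one zero eigenvalue. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{B}.}
Choose a framing of $\Sigma$ whose class in $\pi_n^s$ has order prime to $6$. By Theorem \ref{A}, there is a framed bordism $W$ from a Ricci positive manifold $M$ to $\Sigma$.

Put $k=\lfloor(n-1)/2\rfloor$. After framed surgeries in its interior, $W$ is $k$-connected \cite{KM63}, and hence so is the pair $(W,\Sigma)$. As $k\le\dim W-4$, the bordism has a handle decomposition on $\Sigma$ without handles of index at most $k$ \cite{Wa71}. Turning it over, and cancelling any $0$-handles, we see that $\Sigma$ is obtained from $M$ by surgeries on spheres of dimension at most $n-k-1=\lfloor n/2\rfloor$. Proposition \ref{surgery} now gives the required metric. \qed

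\end{document}
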